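\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\VC}{\mathcal{VC}}\newcommand{\VCC}{\mathcal{VC}_{\mathrm{Cartan}}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Aut}{\operatorname{Aut}}
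\newcommand{\Inv}{\operatorname{Inv}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\mathrm{id}}\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf All regular subalgebras of the hyperfinite II$_1$ factor,\\[0.5ex] and vanishing cohomology beyond amenability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We classify the regular von Neumann subalgebras $B$ of the hyperfinite II$_1$ factor $R$ up to conjugacy, with no assumption on $B'\cap R$. The invariant consists of three amenable groupoids, a relative $3$-cohomology class and two types, and we determine its range. The case $B'\cap R=\cZ(B)$ is a theorem of Popa, Shlyakhtenko and Vaes. We also show that the vanishing of $2$-cohomology behind their theorem, both on II$_1$ factors and on Cartan inclusions, holds for surface groups and many other one-ended nonamenable groups. For finite graphs of finitely generated free groups with cyclic edge groups, we prove that both vanishing properties are equivalent to treeability.
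\end{abstract}

\section{Introduction}

A von Neumann subalgebra $B$ of the hyperfinite II$_1$ factor $R$ is regular if its normalizer $\cN_R(B)\subset\cU(R)$ generates $R$. Two classical theorems classify such subalgebras in extreme cases. The maximal abelian ones are all conjugate \cite{CFW81}, and an irreducible regular subfactor is determined by the amenable group $\cN_R(B)/\cU(B)$ \cite{O85}. Building on \cite{ST85}, Popa, Shlyakhtenko and Vaes \cite{PSV18} found a common generalization: when $B'\cap R=\cZ(B)$, the type of $B$ and one discrete measured groupoid form a complete invariant.

The condition $B'\cap R=\cZ(B)$ excludes all reducible subfactors and all abelian subalgebras that are not maximal abelian. The later classification in type III \cite{Ch23} also assumes a relative commutant condition. For reducible regular subfactors, a crossed product decomposition over $B\vee(B'\cap R)$ is known \cite{Ca11}. Those of finite index have depth at most $2$, so that \cite{P94} applies to them. We refer to \cite{BGGP26} for a recent account, including examples showing that the Weyl group is no longer a complete invariant.

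Our first theorem removes the condition. Put $C=B'\cap R$. The normalizer of $B$ acts, modulo inner automorphisms, on each of $B$, $B\vee C$ and $C$. This gives three groupoids and two morphisms
$$\cH \xleftarrow{\ p\ } \cG \xrightarrow{\ q\ } \cK ,$$
which we call a \emph{span} (Definition \ref{def.span}). The actions of $\cH$ on $B$ and of $\cK$ on $C$ need not be cocycle actions. They have scalar $3$-cocycles as obstructions, and the inclusion provides a specific trivialization on $\cG$ of the product of these obstructions. We obtain a class $\chi$ in a relative cohomology group $H^3(\cH,\cG,\cK)$. Finally, $B$ and $C$ are homogeneous, with fibers $N_m$ and $N_n$, where $N_k=M_k(\C)$ and $N_\infty=R$. We write $\Inv(B\subset R)$ for the span together with $\chi$, $m$ and $n$.

\begin{letterthm}\label{thmA}
Let $R$ be the hyperfinite II$_1$ factor.
\begin{enumerate}
\item Two regular von Neumann subalgebras $B_1,B_2\subset R$ are conjugate by an automorphism of $R$ if and only if $\Inv(B_1\subset R)\cong\Inv(B_2\subset R)$.
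\item A span, a class $\chi\in H^3(\cH,\cG,\cK)$ and numbers $m,n\in\{1,2,\ldots,\infty\}$ arise from a regular subalgebra of $R$ if and only if the following hold: $\cH$ is amenable; $\cH$ has trivial isotropy if $m<\infty$; $\cK$ has trivial isotropy if $n<\infty$; and $\cG^{(0)}$ is nonatomic if $m,n<\infty$.
\end{enumerate}
\end{letterthm}

When $B'\cap R=\cZ(B)$, the span is determined by $\cG$ and the cohomology group is trivial, so that we recover \cite[Theorem B.1]{PSV18}. In general, one span can carry uncountably many conjugacy classes, even for subfactors with $B'\cap R\cong\C^2$ (Section \ref{sec.examples}). The analytic input for Theorem \ref{thmA} is Masuda's classification of groupoid kernels \cite{M22}. What we add is the invariant, and the decomposition of an arbitrary regular inclusion into two such kernels.

The other main theorem of \cite{PSV18} says that free cocycle actions of amenable groupoids on II$_1$ factors, and on Cartan inclusions, have vanishing $2$-cohomology. Following \cite{P18,PSV18}, we denote by $\VC$ and $\VCC$ the classes of countable groups with these two properties. Popa \cite{P18} proved that $\VC$ contains the amenable groups and their free products amalgamated over a finite subgroup, and noted that no other examples were known. There is now a locally compact version of this result \cite{N26}, but we know of no earlier example of a one-ended nonamenable group in either class. We construct many.

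Call nontrivial elements $w_1,\ldots,w_r$ of a free group \emph{independent} if none of them is a proper power and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$.

\begin{letterthm}\label{thmB}
Let $F$ be a finitely generated free group and let $w_1,\ldots,w_r\in F$ be independent. Let $\Gamma$ be the fundamental group of a connected graph of groups with vertex groups $F,H_1,\ldots,H_s$ and $r$ infinite cyclic edge groups, where the $i$-th edge identifies $w_i$ with an element of infinite order in one of the $H_c$. If all $H_c$ belong to $\VC$, resp.\ $\VCC$, then so does $\Gamma$.

Both classes are moreover closed under finite index overgroups. In particular, they contain every group that is virtually the fundamental group of a closed surface.
\end{letterthm}

It was suggested in \cite[Remarks 4.5]{P18} and \cite[Section 6]{PSV18} that vanishing cohomology characterizes treeability. We prove this for a natural class of groups.

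\begin{letterthm}\label{thmC}
Let $\Gamma$ be the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma\in\VC$.
\item[(ii)] $\Gamma\in\VCC$.
\item[(iii)] $\Gamma$ is treeable.
\item[(iv)] $\Gamma$ has no subgroup isomorphic to $\F_2\times\Z$.
\end{enumerate}
\end{letterthm}

Treeability was known for surface groups, for amalgams along certain special words \cite{G05,Alo14} and for elementarily free groups \cite{BTW07,CGMT21}. We are not aware of an earlier proof of (iv)$\Rightarrow$(iii). By \cite{P18}, $L(\Gamma)$ embeds into $L(\F_2)$ for every $\Gamma\in\VC$, and thus for all the groups that we show to be in $\VC$. For hyperbolic surface groups, Shlyakhtenko \cite{Sh26} recently proved more than such an embedding: $L(\Gamma)$ is a free group factor.

To prove Theorem \ref{thmB}, we untwist the cocycle on each $H_c$, and then have to untwist it on $F$ with prescribed behavior on the words $w_i$. This is Theorem \ref{thm.words}. The difficulty is that a generator occurs several times in these words, so that correcting one occurrence disturbs the others. We split each $w_i$ into infinitely many blocks, arranged in levels, in such a way that a block of level $k$ can be corrected exactly while disturbing only level $k+1$. The error then disappears at infinity, much as in the use of one-ended spanning forests in \cite{CGMT21}. A single block is corrected by Connes' Rokhlin theorem and an open mapping theorem in the factor case, and by Alpern's multiple Rokhlin tower theorem in the Cartan case.

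Theorem \ref{thmA} is proved in Section \ref{sec.class}. Theorems \ref{thmB} and \ref{thmC} are proved in Sections \ref{sec.vanish} and \ref{sec.words}, which can be read separately. Section \ref{sec.examples} contains examples and indicates what remains open.

\section{Groupoids, anomalous actions and crossed products}\label{sec.prelim}

We use the conventions of \cite[Section 2]{PSV18}. Von Neumann algebras have separable predual, groupoids are discrete measured, all fields are measurable and null sets are discarded. We write $C^k(\cG)$ and $Z^k(\cG)$ for the normalized $\T$-valued cochains and cocycles on $\cG$. For a $2$-cochain, $\partial a(g,h,k)=a(h,k)\,a(g,hk)\,\overline{a(g,h)\,a(gh,k)}$.

\begin{definition}
An \emph{anomalous action} $(\be,v)$ of $\cG$ on a field of factors $(B_x)$ consists of isomorphisms $\be_g:B_{s(g)}\to B_{t(g)}$ and unitaries $v(g,h)\in B_{t(g)}$, trivial when an argument is a unit, such that $\be_g\be_h=\Ad v(g,h)\circ\be_{gh}$. Its \emph{anomaly} $\om\in Z^3(\cG)$ is defined by
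$$\be_g(v(h,k))\,v(g,hk)=\om(g,h,k)\,v(g,h)\,v(gh,k).$$
The action is \emph{free} if $\be_g$ is outer whenever $s(g)=t(g)$ and $g$ is not a unit.
\end{definition}

Cocycle actions are the anomalous actions with $\om=1$. The \emph{perturbation} of $(\be,v)$ by unitaries $b_g\in B_{t(g)}$, equal to $1$ on units, is $(\Ad b_g\circ\be_g,\ b_g\be_g(b_h)v(g,h)b_{gh}^*)$. It has the same anomaly. Replacing $v$ by $av$, with $a\in C^2(\cG)$, multiplies the anomaly by $\partial a$. Two anomalous actions are \emph{cocycle conjugate} if a field of isomorphisms carries one to a perturbation of the other.

\begin{theorem}[Masuda \cite{M22}]\label{thm.masuda}
Let $\cG$ be an ergodic amenable groupoid, $\om\in Z^3(\cG)$ and $k\in\{1,2,\ldots,\infty\}$. If $k<\infty$, assume that $\cG$ has trivial isotropy. Up to cocycle conjugacy, there is exactly one free anomalous action of $\cG$ with anomaly $\om$ on a field of factors isomorphic to $N_k$.
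\end{theorem}

For $k=\infty$, uniqueness is \cite[Theorem 2.2]{M22}, where the invariants are trivial for free actions on $R$, and existence is proved in \cite[Section 6]{M22}. For $k<\infty$, the groupoid is a hyperfinite equivalence relation, so that $H^2(\cG,\T)$ and $H^3(\cG,\T)$ vanish \cite{CFW81,FM77}. After trivializing the field, every anomalous action can be perturbed to $(\id,a)$ with $a$ scalar and $\partial a=\om$. Such an $a$ exists and is unique up to a coboundary.

We also use the following facts, for which we refer to \cite[Sections 1 and 2]{PSV18}. Let $M$ be tracial and let $D\subset M$ be regular with $D'\cap M=\cZ(D)$. Then $M=D\rtimes_{\al,u}\cG$ for a canonical probability measure preserving (pmp) groupoid $\cG=\cG_{D\subset M}$ and a free cocycle action $(\al,u)$ on the central decomposition of $D$, determined up to perturbation. Conversely, a free cocycle action of a pmp groupoid on a field of finite factors gives such an inclusion. Cocycle conjugacies extend to isomorphisms of the crossed products. Finally, $M$ is a factor iff $\cG$ is ergodic, and $M$ is amenable iff $D$ and $\cG$ are.

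\section{Classification of all regular subalgebras}\label{sec.class}

In this section, we construct the invariant and prove Theorem \ref{thmA}.

\begin{definition}\label{def.span}
A \emph{span} consists of ergodic pmp groupoids $\cH,\cG,\cK$, with unit spaces $X=\cH^{(0)}$ and $Y=\cG^{(0)}=\cK^{(0)}$, and of morphisms $p:\cG\to\cH$ and $q:\cG\to\cK$ such that
\begin{itemize}
\item $\pi=p|_Y:Y\to X$ preserves the measure, and $p$ maps $s^{-1}(y)$ bijectively onto $s^{-1}(\pi(y))$ for all $y\in Y$;
\item $q$ is surjective and is the identity on $Y$.
\end{itemize}
We put
$$H^3(\cH,\cG,\cK)=\frac{\{(\om,\eta,c)\in Z^3(\cH)\times Z^3(\cK)\times C^2(\cG)\mid \partial c=p^*\om\cdot q^*\eta\}}{\{(\partial a,\partial b,\ p^*a\cdot q^*b\cdot\partial e)\mid a\in C^2(\cH),\ b\in C^2(\cK),\ e\in C^1(\cG)\}}.$$
An isomorphism of spans is a triple of groupoid isomorphisms intertwining the maps $p$ and $q$. An isomorphism of invariants is an isomorphism of spans that preserves $\chi$, the numbers $m,n$ being the same.
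\end{definition}

So $\cG=\cH\ltimes Y$ for an ergodic pmp action of $\cH$, and $\cK$ is the quotient of $\cG$ by a normal bundle of isotropy subgroups.

\subsection*{Construction of the invariant}

Let $B\subset R$ be regular. Put $C=B'\cap R$ and $D=B\vee C$. Then $D'\cap R=C'\cap C$, so that
$$D'\cap R=\cZ(D)=\cZ(C)\supset\cZ(B).$$
Write $\cZ(B)=L^\infty(X)$ and $\cZ(C)=L^\infty(Y,\nu)$, with factor map $\pi:Y\to X$. Let $(B_x)_{x\in X}$ and $(C_y)_{y\in Y}$ be the central decompositions. For $b\in B$, the element $E_C(b)$ lies in the closed convex hull of the $\cU(B)$-conjugates of $b$, and hence equals $E_{\cZ(B)}(b)$. Therefore $\tau(bc)=\int_Y\tau(b_{\pi(y)})\tau(c_y)\,d\nu(y)$ for $c\in C$. It follows that $bc\mapsto(b_{\pi(y)}\ot c_y)_y$ extends to an isomorphism
\begin{equation}\label{eq.D}
D\cong\int_Y^\oplus B_{\pi(y)}\ovt C_y\;d\nu(y).
\end{equation}

Choose a countable subgroup $\Lambda<\cN_R(B)$ that generates $R$. It also normalizes $C$ and $D$. So $D$ is regular, and we put $\cG=\cG_{D\subset R}$. The group $\Lambda$ acts on $X$ and $Y$, and $\Ad\lambda$ decomposes into isomorphisms $\be_{\lambda,x}:B_x\to B_{\lambda x}$ and $\gamma_{\lambda,y}:C_y\to C_{\lambda y}$. On \eqref{eq.D}, it acts by $\be_{\lambda,\pi(y)}\ot\gamma_{\lambda,y}$. Define
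\begin{align*}
\Lambda^B_x&=\{\lambda\mid\lambda x=x,\ \be_{\lambda,x}\text{ is inner}\},\\
\Lambda^C_y&=\{\lambda\mid\lambda y=y,\ \gamma_{\lambda,y}\text{ is inner}\},\\
\Lambda^D_y&=\{\lambda\mid\lambda y=y,\ \be_{\lambda,\pi(y)}\ot\gamma_{\lambda,y}\text{ is inner}\}.
\end{align*}
These are measurable, conjugation equivariant fields of subgroups. The natural morphism $\Lambda\ltimes Y\to\cG$ is onto because $\Lambda$ generates $R$. Its kernel is $\Lambda^D$ because $\cG$ acts freely. We set
$$\cH=(\Lambda\ltimes X)/\Lambda^B\quad\text{and}\quad\cK=(\Lambda\ltimes Y)/\Lambda^C.$$
The key observation is that
\begin{equation}\label{eq.kernels}
\Lambda^B_{\pi(y)}=\Lambda^D_y\subset\Lambda^C_y .
\end{equation}
Indeed, if a tensor product of automorphisms of factors is inner, then both are inner. So $\Lambda^D_y$ is contained in the other two groups. Conversely, fix $\lambda$ and let $z\in\cZ(B)$ correspond to $\{x\mid\lambda\in\Lambda^B_x\}$. By measurable selection, $\Ad\lambda=\Ad b$ on $Bz$ for some $b\in\cU(Bz)$. Then $b^*\lambda z\in C$, so that $\lambda z\in\cU(Dz)$. Thus $\lambda\in\Lambda^D_y$ whenever $\lambda\in\Lambda^B_{\pi(y)}$.

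By \eqref{eq.kernels}, the maps $(\lambda,y)\mapsto(\lambda,\pi(y))$ and $(\lambda,y)\mapsto(\lambda,y)$ induce $p:\cG\to\cH$ and $q:\cG\to\cK$. The source fibers of $\cG$ at $y$ and of $\cH$ at $\pi(y)$ are both equal to $\Lambda/\Lambda^D_y$. Since $\cG$ is ergodic, so are $\cH$ and $\cK$, and we have a span. If we enlarge $\Lambda$, then $\cG$ does not change, and we get injective morphisms $\cH\to\cH'$ and $\cK\to\cK'$ that are compatible with the surjections from $\cG$. They are therefore isomorphisms, and the span does not depend on $\Lambda$. By ergodicity and \cite{C76}, we have $B_x\cong N_m$ and $C_y\cong N_n$ for constants $m,n$.

Measurable sections $\cH\to\Lambda\ltimes X$ and $\cK\to\Lambda\ltimes Y$, together with a choice of implementing unitaries, give free anomalous actions $(\be,v)$ of $\cH$ on $(B_x)$ and $(\gamma,w)$ of $\cK$ on $(C_y)$. Let $\om$ and $\eta$ be their anomalies. The isomorphisms $\be_h$ and $\gamma_k$ are canonical modulo inner automorphisms. Write $R=D\rtimes_{\al,u}\cG$. After a perturbation, we have the first of the equalities
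\begin{equation}\label{eq.model}
\al_g=\be_{p(g)}\ot\gamma_{q(g)},\qquad u(g,h)=\overline{c(g,h)}\;v(p(g),p(h))\ot w(q(g),q(h)).
\end{equation}
Since the fibers of $D$ are factors, the second then holds for a unique $c\in C^2(\cG)$. As $(\al,u)$ has trivial anomaly, $\partial c=p^*\om\cdot q^*\eta$. We define $\chi=[\om,\eta,c]$.

This class does not depend on the choices. Perturbing $(\be,v)$ and $(\gamma,w)$, and perturbing $(\al,u)$ by the tensor product of the same unitaries, leaves $(\om,\eta,c)$ unchanged. Once $\be$ and $\gamma$ are fixed, we can only multiply $v$ and $w$ by scalar $2$-cochains, and perturb $(\al,u)$ by a scalar $1$-cochain. These changes multiply $(\om,\eta,c)$ by precisely the elements of the denominator in Definition \ref{def.span}. So $\Inv(B\subset R)$ is well defined. Moreover, \emph{every} representative of $\chi$ occurs for suitable choices.

\begin{proof}[Proof of Theorem \ref{thmA}]
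1.\ The invariant is canonical, so conjugate subalgebras have isomorphic invariants. Conversely, assume that the invariants of $B_1$ and $B_2$ are isomorphic, and identify the two spans. By the last remark above, we can make our choices such that \eqref{eq.model} holds for both inclusions with the same triple $(\om,\eta,c)$.

The groupoid $\cG$ is amenable. We check that in any span, $\cG$ is amenable iff $\cH$ is, and that $\cK$ is then amenable too. By \cite[Section 3.2]{AR00}, amenability of $\cG$ means that there are fields of probability measures $\xi_l^y$ on $t^{-1}(y)$ with $\|g\xi_l^{s(g)}-\xi_l^{t(g)}\|_1\to0$ for a.e.\ $g$. The fields $q_*\xi_l^y$ then work for $\cK$. Let $(\nu_x)$ be the disintegration of $\nu$ over $X$. It is $\cH$-equivariant because $\cG$ and $\cH$ are pmp. By dominated convergence, the fields $\int p_*\xi_l^y\,d\nu_x(y)$ work for $\cH$. In the other direction, fields for $\cH$ pull back to $\cG$, since $p$ is bijective on fibers.

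We can now apply Theorem \ref{thm.masuda} to $\cH$. It gives isomorphisms $\theta_x:B_{1,x}\to B_{2,x}$ carrying $(\be_1,v_1)$ to the perturbation of $(\be_2,v_2)$ by unitaries $b_h$. Applied to $\cK$, it gives $\theta'_y:C_{1,y}\to C_{2,y}$ and unitaries $b'_k$ in the same way. Since $c$ is the same on both sides, \eqref{eq.model} shows that $\theta_{\pi(y)}\ot\theta'_y$ carries $(\al_1,u_1)$ to the perturbation of $(\al_2,u_2)$ by $b_{p(g)}\ot b'_{q(g)}$. The resulting isomorphism $D_1\to D_2$ thus extends to an automorphism of $R$. By \eqref{eq.D}, it maps $B_1$ onto $B_2$.

2.\ We have seen that $\cH$ must be amenable. The conditions on the isotropy are necessary because matrix algebras have no outer automorphisms. If $m,n<\infty$ and $Y$ has an atom, then $\cG$ is a finite equivalence relation and $D\rtimes\cG$ is finite dimensional. So the last condition is necessary as well.

Conversely, assume that the conditions hold and let $(\om,\eta,c)$ represent $\chi$. Theorem \ref{thm.masuda} provides free anomalous actions $(\be,v)$ of $\cH$ on $N_m$ and $(\gamma,w)$ of $\cK$ on $N_n$, with anomalies $\om$ and $\eta$. Then \eqref{eq.model} defines a cocycle action of $\cG$ on $D=L^\infty(Y)\ovt N_m\ovt N_n$. It is free, because $\be$ is free and $p$ sends non-units to non-units. The crossed product $M$ is an infinite dimensional amenable finite factor, so $M\cong R$ by \cite{C76}. Put
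$$B=L^\infty(X)\ovt N_m\ot1\quad\text{and}\quad C=L^\infty(Y)\ovt 1\ovt N_n.$$

Let $a\in B'\cap M$ have Fourier coefficients $a(g)\in N_m\ovt N_n$, $g\in\cG$. Commutation with $L^\infty(X)$ gives $a(g)=0$ unless $s(p(g))=t(p(g))$. Commutation with $N_m$ gives $(b\ot1)a(g)=a(g)(\be_{p(g)}(b)\ot1)$ for all $b\in N_m$. If $a(g)\neq0$, a nonzero slice of $a(g)$ shows that $\be_{p(g)}$ is inner. Then $p(g)$ is a unit, and so is $g$. Hence $B'\cap M=B'\cap D=C$.

Cover $\cH$ by countably many sets $\cU$ that both $s$ and $t$ map bijectively onto $X$. The sets $p^{-1}(\cU)$ have the same property in $\cG$, and they cover $\cG$. By \eqref{eq.model}, the corresponding canonical unitaries normalize $B$. Together with countable dense subgroups of $\cU(B)$ and $\cU(C)$, they generate a group $\Lambda<\cN_M(B)$ with $\Lambda''=M$. So $B$ is regular. Since $\be$ and $\gamma$ are free, the construction of the invariant with this $\Lambda$ returns the given span. By \eqref{eq.model}, it returns the class $\chi$.
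\end{proof}

\section{\boldmath Vanishing of $2$-cohomology for graphs of groups}\label{sec.vanish}

We treat $\VC$ and $\VCC$ together. Let $(\al,u)$ be a free cocycle action of a countable group $\Gamma$ on a II$_1$ factor $B$, and let $U_g\in M=B\rtimes\Gamma$ be the canonical unitaries. In the \emph{factor case}, put $\cN=\cU(B)$ and take all projections in $B$. In the \emph{Cartan case}, $\al$ preserves a Cartan subalgebra $A=L^\infty(X,\mu)$, it is outer on the associated equivalence relation, and $u$ has values in $\cN=\cN_B(A)$. We then take all projections in $A$.

Let $\cV_g$ be the set of partial isometries $vU_gp$, where $v\in\cN$ and $p$ is a projection. Let $\cU_g(p)\subset\cV_g$ consist of those whose initial and final projections equal $p$. In both cases, any two projections of equal trace are the initial and final projections of an element of $\cV_g$. Also, $\cV_g$ is closed under sums with orthogonal initial and orthogonal final projections, and $\cU_g(1)$ is $\|\cdot\|_2$-closed. We call $S,T\in\cU_g(p)$ \emph{conjugate} if $S=vTv^*$ for some $v\in\cU_e(p)$.

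A \emph{lift on $p$} of a subgroup $H<\Gamma$ is a homomorphism $\rho:H\to\cU(pMp)$ with $\rho(h)\in\cU_h(p)$ for all $h$. When $p=1$, we simply speak of a lift. The cocycle $u$ is a coboundary iff $\Gamma$ has a lift, and $\VC$, resp.\ $\VCC$, is the class of groups for which this always holds. If $H$ belongs to the relevant class, then $H$ has a lift on every $p\neq0$. Indeed, arbitrary elements $V_h\in\cU_h(p)$ with $V_e=p$ define a free cocycle action of $H$ on $pBp$, resp.\ on $Ap\subset pBp$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Say that the $i$-th edge identifies $w_i$ with $h_i\in H_{c(i)}$. Number the edges such that $c(i)=i$ for $i\leq s$. Then
$$\Gamma=\langle F,H_1,\ldots,H_s,t_1,\ldots,t_r\mid t_iw_it_i^{-1}=h_i,\ t_1=\cdots=t_s=e\rangle,$$
and the vertex groups embed in $\Gamma$. Fix a free cocycle action of $\Gamma$. Let $\kappa_{i,k}$ be the numbers given by Theorem \ref{thm.words} below. Choose a partition of $1$ into projections $q_{k_1,\ldots,k_r}$ of trace $\prod_i\kappa_{i,k_i}$. Let $\sigma_c$ be a lift of $H_c$ that is a direct sum of lifts on these projections. Then $T_i=U_{t_i}^*\sigma_{c(i)}(h_i)U_{t_i}\in\cU_{w_i}(1)$ commutes with a partition of $1$ into projections of traces $(\kappa_{i,k})_k$.

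By Theorem \ref{thm.words}, there are a lift $\rho$ of $F$ and elements $V_i\in\cU_{t_i}(1)$ such that
$$V_i\,\rho(w_i)\,V_i^*=\sigma_{c(i)}(h_i)\quad\text{for all }i.$$
Replace $\sigma_c$ by $\Ad V_c^*\circ\sigma_c$ and $V_i$ by $V_{c(i)}^*V_i$. These equalities persist, and now $V_1=\cdots=V_s=1$. So $\rho$, the $\sigma_c$ and $t_i\mapsto V_i$ define a lift of $\Gamma$.

Next, let $\Gamma$ be any group with a subgroup $H$ of finite index $d$ in the class. Take a lift $\sigma$ of $H$ on a projection $p$ of trace $1/d$. Take representatives $g_x$ of the cosets $x\in\Gamma/H$, and $V_x\in\cV_{g_x}$ with $V_x^*V_x=p$ and $\sum_xV_xV_x^*=1$. Then $g\mapsto\sum_xV_{gx}\,\sigma(g_{gx}^{-1}gg_x)\,V_x^*$ is a lift of $\Gamma$.

Finally, both classes contain the free groups, and they contain the amenable groups by \cite[Theorem A]{PSV18}. A nonamenable closed surface group is the amalgam of $\langle a,b\rangle\cong\F_2$ with another free group along $[a,b]$ or $a^2b^2$. Neither word is a proper power.
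\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
(i)$\Rightarrow$(iv). By \cite[Theorem 0.2]{P18}, a group in $\VC$ has no infinite subgroup with nonamenable centralizer.

(ii)$\Rightarrow$(iii) is \cite[Proposition 6.3]{PSV18}.

(iii)$\Rightarrow$(iv). By \cite{G00}, treeability passes to subgroups and $\F_2\times\Z$ is not treeable.

(iv)$\Rightarrow$(i), (ii). Lifts of the factors of a free product combine to a lift of the free product. So we may assume that all edge groups are infinite. In each vertex group $F_v$, choose independent elements $w_{v,i}$ such that every incident edge group is conjugate into one of the $\langle w_{v,i}\rangle$. After conjugating the edge maps, we may assume that it is contained in one of them. Add a vertex with group $\langle w_{v,i}\rangle$, join it to $v$ by an edge with the same group, and reattach the original edges to these new vertices. This does not change $\Gamma$.

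Delete the old vertices and the edges at them. Each remaining component is a finite graph of infinite cyclic groups. We claim that its fundamental group $H<\Gamma$ is amenable. A vertex group $\langle a\rangle$ is commensurated in $H$. So the relations $ha^kh^{-1}=a^l$ define a homomorphism $\Delta:H\to\Q^*$, $\Delta(h)=l/k$. If $H$ contained $\F_2$, then so would $\ker\Delta$. Two free generators in $\ker\Delta$ commute with a common nontrivial power of $a$, contradicting (iv). Thus $H$ contains no $\F_2$. By \cite{PV91}, it then fixes a vertex, an end or a pair of ends of its Bass--Serre tree. The stabilizer of an end is an extension of a subgroup of $\Z$ by an increasing union of cyclic groups. This proves the claim.

So the groups of all components belong to $\VC\cap\VCC$. Now put the old vertices back one at a time. At each step, Theorem \ref{thmB} applies to the component that is created.
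\end{proof}

\section{Prescribing a lift on independent words}\label{sec.words}

We keep the notation introduced at the start of Section \ref{sec.vanish}.

\begin{theorem}\label{thm.words}
Let $w_1,\ldots,w_r$ be independent elements of a finitely generated free group $F$. There exist numbers $\kappa_{i,k}\geq0$, with $\sum_{k\geq0}\kappa_{i,k}=1$ for each $i$, such that the following holds for every free cocycle action of $F$, in both the factor case and the Cartan case.

If each $T_i\in\cU_{w_i}(1)$ commutes with a partition of $1$ into projections of traces $(\kappa_{i,k})_{k\geq0}$, then $F$ has a lift $\rho$ such that $\rho(w_i)$ is conjugate to $T_i$ for all $i$.
\end{theorem}

We say that $v\in\cN$ is \emph{supported on} a projection $f$ if $v(1-f)=1-f$. In the Cartan case, we identify projections with subsets of $X$, and let $S\in\cU_g(p)$ act on the set $p$ by the transformation that it induces. For $g\neq e$, this transformation has no fixed points, by outerness.

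\begin{definition}
Let $S\in\cU_g(p)$. A projection $f\leq p$ \emph{controls} $S$ if
\begin{itemize}
\item in the factor case: $pBp=\sum_{t=0}^LS^{-t}(fBf)S^t$ for some $L$;
\item in the Cartan case: a.e.\ $S$-orbit in $p$ meets $f$, and the integers $t\geq1$ with $\mu(f\cap S^{-t}f)>0$ have greatest common divisor $1$.
\end{itemize}
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm.words}]
Fix a basis of $F$. Replacing $w_i$ by $g^{-1}w_ig$ and $T_i$ by $U_g^*T_iU_g$, we may assume that each $w_i$ is cyclically reduced. Let $a_i$ be the first letter of $w_i$, which is a basis element or the inverse of one. The \emph{prefixes} of $w_j$ include $e$ and $w_j$. Define
\begin{equation}\label{eq.O}
O_i=\{(j,g)\neq(i,e)\mid g\text{ is a prefix of }w_j\text{ that is followed by }a_i\text{ or ends in }a_i^{-1}\}.
\end{equation}
This set lists the occurrences of $a_i^{\pm1}$ in all the words, apart from the first letter of $w_i$.

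Lemma \ref{lem.model} below provides a pmp action $F\curvearrowright(Z,\zeta)$, partitions $Z=\bigsqcup_{k\geq0}Z_{i,k}$ into $w_i$-invariant sets, and integers $L_k\geq1$, such that the sets
$$E_{i,k}=Z_{i,k}\cap\bigcap_{(j,g)\in O_i}g^{-1}Z_{j,k+1}$$
have the following property:
\begin{equation}\label{eq.pairs}
\text{for all }x,y\in Z_{i,k}\text{ there is }0\leq t\leq L_k\text{ with }w_i^tx\in E_{i,k}\text{ and }w_i^ty\in E_{i,k}.
\end{equation}
Put $\kappa_{i,k}=\zeta(Z_{i,k})$. We disregard the pairs $(i,k)$ with $\kappa_{i,k}=0$. Fix a trace preserving embedding of $L^\infty(Z)$ into $B$, resp.\ $A$, and write $[E]$ for the image of $1_E$. Put $p_{i,k}=[Z_{i,k}]$ and $f_{i,k}=[E_{i,k}]$. After conjugating $T_i$, we may assume that it commutes with all $p_{i,k}$.

Call a lift $\rho$ of $F$ \emph{adapted} if $\rho(g)[g^{-1}Z_{j,k}]\rho(g)^*=p_{j,k}$ for all $j,k$ and all prefixes $g$ of $w_j$. Taking $g=w_j$, we see that $\rho(w_j)$ is then the direct sum of the \emph{blocks} $S_{j,k}(\rho)=\rho(w_j)p_{j,k}\in\cU_{w_j}(p_{j,k})$.

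\medskip\noindent\emph{Step 1. There is an adapted lift $\rho$ such that $f_{j,k}$ controls $S_{j,k}(\rho)$ for all $j,k$.}

Let $\cA_{j,k}$ be the finite algebra of subsets of $Z_{j,k}$ generated by the sets $w_j^{-t}E_{j,k}$, $0\leq t\leq L_k$. For fixed $j$, the atoms of all $\cA_{j,k}$ form a countable partition $\cP_j$ of $Z$. Let $\cP$ be the join of the finitely many partitions $g^{-1}\cP_j$, where $g$ is a prefix of $w_j$. It is countable. For each basis element $a$, we can therefore choose $\rho(a)\in\cU_a(1)$ with $\rho(a)[P]\rho(a)^*=[aP]$ for all $P\in\cP$. This defines a lift.

For every letter $a$, we have $\rho(a)[E]\rho(a)^*=[aE]$ whenever both $E$ and $aE$ are unions of atoms of $\cP$. By induction on the length of $g$, it follows that
$$\rho(g)[g^{-1}E]\rho(g)^*=[E]\quad\text{for all }E\in\cA_{j,k}\text{ and all prefixes }g\text{ of }w_j.$$
So $\rho$ is adapted, and $S=S_{j,k}(\rho)$ satisfies $S^{-t}f_{j,k}S^t=[w_j^{-t}E_{j,k}]$ for $0\leq t\leq L_k$. By \eqref{eq.pairs}, any two atoms $P,P'$ of $\cA_{j,k}$ lie in a common set $w_j^{-t}E_{j,k}$. Hence $[P]B[P']\subset S^{-t}f_{j,k}Bf_{j,k}S^t$, which settles the factor case. In the Cartan case, we get that a.e.\ orbit meets $f_{j,k}$. Applying \eqref{eq.pairs} with $y=w_jx$ shows that $E_{j,k}\cap w_j^{-1}E_{j,k}$ is not null, so that $\mu(f_{j,k}\cap S^{-1}f_{j,k})>0$.

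\medskip\noindent\emph{Step 2. The effect of changing one generator.}

Let $\rho$ be adapted and let $v$ be supported on $f_{i,k}$. Define the lift $\rho^v$ by $\rho^v(a_i)=v\rho(a_i)$, leaving the basis elements other than $a_i^{\pm1}$ unchanged. For a prefix $g_0$ of $w_j$, we have
\begin{equation}\label{eq.change}
\rho^v(g_0)=\Bigl(\prod_g\rho(g)\,v^{\pm1}\rho(g)^*\Bigr)\rho(g_0).
\end{equation}
The product runs, from left to right, over the pairs $(j,g)\in O_i\cup\{(i,e)\}$ given by the occurrences of $a_i^{\pm1}$ in $g_0$. The factor for $(i,e)$ is $v$, which is supported on $p_{i,k}$. The factor for $(j,g)\in O_i$ is supported on $\rho(g)f_{i,k}\rho(g)^*\leq p_{j,k+1}$. So all factors commute with all $p_{j,l}$, and $\rho^v$ is adapted. Moreover $S_{i,k}(\rho^v)=vS_{i,k}(\rho)$, and the only other blocks that can change are the $S_{j,k+1}$.

\medskip\noindent\emph{Step 3. Assume that $\rho$ is adapted, that $f_{i,k}$ controls $S_{i,k}(\rho)$, and that $f_{j,k+1}$ controls $S_{j,k+1}(\rho)$ for all $j$. Given $\eps>0$, there is a $v$ supported on $f_{i,k}$ such that $\|v-1\|_2<\eps$, $S_{i,k}(\rho^v)$ is conjugate to $T_ip_{i,k}$, and $f_{j,k+1}$ controls $S_{j,k+1}(\rho^v)$ for all $j$.}

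In the factor case, this follows from \eqref{eq.change} and Lemma \ref{lem.factor}, since $\|v-1\|$ can be taken arbitrarily small and control is an open condition in norm.

In the Cartan case, write $S_j=S_{j,k+1}(\rho)$ and $f_j=f_{j,k+1}$. Call two points of $p_{j,k+1}$ \emph{$j$-close} if they have the form $z$ and $S_j^tz$, where $t\geq1$ and $S_j^lz\notin f_j$ for $0<l<t$. Almost every orbit meets $f_j$ infinitely often in both directions, so each point is $j$-close to finitely many others. Join $x,x'\in f_{i,k}$ by an edge if $\rho(g)x$ and $\rho(g')x'$ are $j$-close for some $(j,g),(j,g')\in O_i$. This graph is locally finite.

It has no loops. Indeed, a loop gives $g'=w_j^tg$ with $t\geq1$, up to exchanging $g$ and $g'$, because $\rho(F)$ acts freely on $X$. Comparing lengths, $g=e$ and $g'=w_j$. Then $w_j$ starts with $a_i$ and ends in $a_i^{-1}$, although it is cyclically reduced.

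Lemma \ref{lem.cartan} gives a set $f'\subset f_{i,k}$ of arbitrarily small measure that contains no edge, and a $v$ supported on $f'$ such that $vS_{i,k}(\rho)$ is conjugate to $T_ip_{i,k}$. By \eqref{eq.change}, the block $S'_j=S_{j,k+1}(\rho^v)$ equals $v_jS_j$, where $v_j$ is supported on
$$W_j=\bigcup_{g\,:\,(j,g)\in O_i}\rho(g)f'.$$
No two points of $W_j$ are $j$-close. Let $z\in W_j$ and let $t\geq1$ be minimal with $S_j^tz\in f_j$. The points $S_jz,\ldots,S_j^tz$ are $j$-close to $z$, so they lie outside $W_j$, and $(S'_j)^tz=S_j^tz\in f_j$. On the other hand, a forward $S'_j$-orbit that avoids $W_j$ is a forward $S_j$-orbit. Thus a.e.\ $S'_j$-orbit meets $f_j$. The condition on the greatest common divisor involves only finitely many $t$, so it persists when $\mu(f')$ is small. Finally, $\|v-1\|_2\leq2\mu(f')^{1/2}$.

\medskip\noindent\emph{Step 4. Conclusion.}

Order the pairs $(i,k)$ first by $k$ and then by $i$. Start from the lift of Step 1, and apply Step 3 to the $l$-th pair with $\eps=2^{-l}$. By Step 2, a block never changes after it has been treated. By Steps 2 and 3, all untreated blocks remain controlled, so the induction can continue. The lifts converge pointwise in $\|\cdot\|_2$ to a lift $\rho$ such that $\rho(w_i)p_{i,k}$ is conjugate to $T_ip_{i,k}$ for all $i,k$. Summing the conjugating elements over $k$ proves the theorem.
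\end{proof}

It remains to prove the lemmas that were used above. The first one is the only place where independence of the words is needed.

\begin{lemma}\label{lem.model}
Let $w_1,\ldots,w_r\in F$ be independent and cyclically reduced, and define $O_i$ by \eqref{eq.O}. There are a pmp action $F\curvearrowright(Z,\zeta)$, partitions $Z=\bigsqcup_{k\geq0}Z_{i,k}$ into $w_i$-invariant Borel sets, and integers $L_k\geq1$, such that \eqref{eq.pairs} holds.
\end{lemma}

\begin{proof}
Embed $F$ into the kernel of $\SL_2(\Z)\to\SL_2(\Z/3\Z)$, which is a nonabelian free group. Let $Q_N$ be the image of $F$ modulo $3^N$, so that $|Q_N|\leq3^{4N}$. Let $Z=\varprojlim Q_N$, with the Haar measure and the left translation action. Denote by $C_{i,N}<Q_N$ the subgroup generated by $w_i$. We claim that there are constants $c,K>0$ such that for all large $N$,
\begin{equation}\label{eq.orders}
|C_{i,N}|\geq c\,3^N\quad\text{and}\quad|C_{i,N}\cap g^{-1}C_{j,N}\,g|\leq K\quad\text{for all }i\text{ and }(j,g)\in O_i.
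\end{equation}

Write $w_i=1+3^aY$ with $a\geq1$ and $Y\not\equiv0\bmod3$. Then $w_i^3=1+3^{a+1}Y'$ with $Y'\equiv Y\bmod3$. Iterating, we get $|C_{i,N}|=3^{N-a}$.

Let $(j,g)\in O_i$ and put $w'=g^{-1}w_jg$. If $j=i$, then $g\neq e$, and $g\neq w_i$ because $w_i$ is cyclically reduced. So $g\notin\langle w_i\rangle$ in that case. Independence now implies that $w_i$ and $w'$ do not commute. Take $b$ such that the matrix $w_iw'-w'w_i$ is nonzero modulo $3^{b+1}$. By Cayley--Hamilton, $w_i^t=\lambda+\lambda'w_i$ with $\lambda,\lambda'\in\Z$. If $w_i^t$ commutes with $w'$ modulo $3^N$, then $3^{N-b}$ divides $\lambda'$. So $w_i^t$ is scalar modulo $3^{N-b}$. It has determinant $1$ and equals $1$ modulo $3$, hence it equals $1$ modulo $3^{N-b}$. There are at most $3^{4b}$ such elements in $Q_N$. This proves \eqref{eq.orders}.

Consider tuples $W=(W_1,\ldots,W_r)$, where $W_j\subset Z$ is clopen and $w_j$-invariant. Call $W$ \emph{rich} if for every $i$ and all $x,y\in Z$, there is a $t\in\Z$ such that
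$$gw_i^tx\in W_j\quad\text{and}\quad gw_i^ty\in W_j\quad\text{for all }(j,g)\in O_i.$$
The tuple $(Z,\ldots,Z)$ is rich. We show that every rich tuple is the componentwise disjoint union of two rich tuples.

Let $W$ be rich and pulled back from $Q_{N_0}$, and let $N\geq N_0$. Color every pair $(j,C_{j,N}z)$, $z\in Q_N$, red or blue, independently and with equal probabilities. This splits each $W_j$ into two $w_j$-invariant clopen sets. Fix $i$ with $O_i\neq\emptyset$ and fix $x,y\in Q_N$. The set
$$G=\{h\in C_{i,N}\mid ghx,\ ghy\in W_j\text{ for all }(j,g)\in O_i\}$$
is a nonempty union of cosets of the kernel of $C_{i,N}\to Q_{N_0}$. So $|G|\geq c\,3^N/|Q_{N_0}|$. Associate to $h\in G$ the set
$$I(h)=\{(j,C_{j,N}ghx),\ (j,C_{j,N}ghy)\mid(j,g)\in O_i\}.$$
It has at most $d=2\max_i|O_i|$ elements. By \eqref{eq.orders}, each of the maps $h\mapsto C_{j,N}ghx$ and $h\mapsto C_{j,N}ghy$ is at most $K$-to-one. So $I(h)$ meets $I(h')$ for at most $d^2K$ elements $h'$. We can thus choose at least $c'3^N$ elements $h\in G$ with pairwise disjoint sets $I(h)$, where $c'>0$ does not depend on $N,i,x,y$.

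The probability that none of these sets is entirely red, or that none is entirely blue, is at most $2(1-2^{-d})^{c'3^N}$. There are at most $r\,3^{8N}$ triples $(i,x,y)$. For large $N$, some coloring therefore makes both the red and the blue tuple rich.

Splitting repeatedly, we find pairwise disjoint rich tuples $(Z_{1,k},\ldots,Z_{r,k})$, $k\geq1$. Put $Z_{j,0}=Z\setminus\bigcup_{k\geq1}Z_{j,k}$. Take $N$ such that the tuple of index $k+1$ is pulled back from $Q_N$. Its richness gives \eqref{eq.pairs} with $L_k=|Q_N|$.
\end{proof}

In the remaining lemmas, $g$ is a group element of infinite order and $S,T\in\cU_g(p)$.

\begin{lemma}\label{lem.factor}
In the factor case, assume that $f$ controls $S$. Then $f$ controls every element of $\cU_g(p)$ that is sufficiently close to $S$ in norm. For every $\delta>0$, there is a $v$ supported on $f$ such that $\|v-1\|<\delta$ and $vS$ is conjugate to $T$.
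\end{lemma}

\begin{proof}
The first statement holds because the surjections form an open subset of the bounded operators $(fBf)^{L+1}\to pBp$.

Working in $pBp$, define for small skew-adjoint $x\in pBp$ and $y\in fBf$ the skew-adjoint element
$$\Phi(x,y)=\log\bigl(e^xe^ySe^{-x}S^*\bigr).$$
This is a smooth map between real Banach spaces, with $\Phi(0,0)=0$ and with derivative $(x,y)\mapsto x-SxS^*+y$ at the origin. For $y\in fBf$, the element $S^{-t}yS^t-y$ lies in the range of $\id-\Ad S$. Since $f$ controls $S$, taking skew-adjoint parts shows that the derivative is onto.

By Graves' theorem \cite{Gr50}, a $C^1$ map between Banach spaces with surjective derivative at a point sends every neighborhood of that point onto a neighborhood of its image. By Lemma \ref{lem.dense}, we can thus find $u\in\cU(pBp)$ and arbitrarily small $x,y$ with $\log(uTu^*S^*)=\Phi(x,y)$. Then $uTu^*=e^x(e^yS)e^{-x}$, and we take $v=e^y+(1-p)$.
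\end{proof}

The next proof adapts Berg's technique \cite{Be74}, as used for Rokhlin automorphisms in \cite{Ki95}, and the stability argument of \cite{HO84}.

\begin{lemma}\label{lem.dense}
In the factor case, $\inf\{\|uTu^*-S\|\mid u\in\cU(pBp)\}=0$.
\end{lemma}

\begin{proof}
We first claim that for every $m\geq1$, there is an $S'\in\cU_g(p)$ with $\|S'-S\|\leq\pi/m$ that cyclically permutes $m$ orthogonal projections of total trace at least $\tau(p)/4$.

To prove the claim, we pass to the corner and assume that $p=1$. All nonzero powers of $\Ad S$ are outer. By Connes' Rokhlin theorem \cite[Theorem 1.2.5]{C75}, there are partitions of $1$ into projections $F_0,\ldots,F_{2m}$ that $\Ad S$ permutes cyclically up to an arbitrarily small error in $\|\cdot\|_2$. We may take them of equal trace. Then $S=zV$, where $V$ permutes the $F_j$ exactly and $z\in\cU(B)$ has $\|z-1\|_2$ as small as we wish. Let $e$ be the spectral projection of $z$ for $\{\lambda\mid|\lambda-1|>\pi/2m\}$. Put
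$$S_1=(ze+1-e)V\quad\text{and}\quad q=F_0\wedge\bigwedge_{j=1}^{2m}V^{-j}(1-e)V^j.$$
Then $\|S_1-S\|\leq\pi/2m$ and $S_1^jq=V^jq$ for $0\leq j\leq2m$. Writing $\theta=\Ad S_1$, the projections $q_j=\theta^j(q)$, $0\leq j\leq2m$, are therefore orthogonal. If $\|z-1\|_2$ is small enough, then $\tau(q)\geq(2m+1)^{-1}-2m\,\tau(e)\geq1/4m$.

Take $y\in B$ with $y^*y=q_0$ and $yy^*=q_m$. Let $P(\phi)$ be the range projection of $\sin(\phi)q_0+\cos(\phi)y$, and put $P_j=\theta^j(P(j\pi/2m))\leq q_j+q_{j+m}$. The projections $P_1,\ldots,P_m$ are orthogonal, of trace $\tau(q)$, and $P_0=q_m=P_m$. For $1\leq j\leq m$, a rotation over the angle $\pi/2m$ in the copy of $M_2(\C)$ generated by $\theta^j(y)$ carries $\theta(P_{j-1})$ to $P_j$. These $m$ rotations have orthogonal supports. So they combine into a unitary $z'$ with $\|z'-1\|\leq\pi/2m$, and $S'=z'S_1$ proves the claim.

Fix $m$. Apply the claim with $2m,4m,8m,\ldots$, each time in the corner complementary to the projections already obtained. The traces of these corners tend to $0$. Grouping the projections by their index modulo $m$, we get in the limit an $S'\in\cU_g(p)$ with $\|S'-S\|\leq\pi/m$ that cyclically permutes a partition $P_0,\ldots,P_{m-1}$ of $p$. Choose $T'$ and $Q_0,\ldots,Q_{m-1}$ for $T$ in the same way.

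Let $y_0\in B$ be a partial isometry from $Q_0$ to $P_0$. Then so is $y_m=S'^{-m}y_0T'^m$. Write $y_m=e^{ih}y_0$ with $h=h^*\in P_0BP_0$ and $\|h\|\leq\pi$, and put $y_j=e^{ijh/m}y_0$. Then
$$u=\sum_{j=0}^{m-1}S'^jy_jT'^{-j}=\sum_{j=1}^{m}S'^jy_jT'^{-j}$$
is a unitary in $pBp$, and $\|S'uT'^*-u\|=\max_j\|y_{j-1}-y_j\|\leq\pi/m$. So $\|uTu^*-S\|\leq3\pi/m$.
\end{proof}

For the last lemma, we need Alpern's theorem (\cite{Al81}, see also \cite{AP08}). Let $T$ be an aperiodic pmp automorphism of a standard probability space. Let $c_n\geq0$ satisfy $\sum_{n\geq1}nc_n=1$ and $\gcd\{n\mid c_n>0\}=1$. Then there are sets $e_n$ of measure $c_n$ such that the sets $T^le_n$, $0\leq l<n$, partition the space.

\begin{lemma}\label{lem.cartan}
In the Cartan case, assume that $f$ controls $S$. Let $\cE$ be a locally finite Borel graph on $f$, without loops, that is contained in a countable pmp equivalence relation. For every $\delta>0$, there are a set $f'\subset f$ with $\mu(f')<\delta$ that contains no edge of $\cE$, and a $v$ supported on $f'$, such that $vS$ is conjugate to $T$.
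\end{lemma}

\begin{proof}
Both $S$ and $T$ are aperiodic. Call a subset of $f$ \emph{discrete} if it contains no edge. We first find a small discrete set that controls $S$. A locally finite Borel graph has a countable Borel coloring \cite{KST99}, so we can partition $f$ into discrete sets $D_n$. Denote by $\widehat E$ the $S$-saturation of $E$. A set $E\subset f$ controls $S$ if it satisfies the following countably many conditions.
\begin{enumerate}
\item[(a)] For $n,l\geq1$: $\mu(\widehat{D_n}\setminus\widehat E)<1/l$.
\item[(b)] For a prime $d$: $\mu(E\cap S^{-t}E)>0$ for some $t\notin d\Z$.
\end{enumerate}
Each condition is open in the measure algebra and passes to larger sets.

Each condition also holds for discrete sets of arbitrarily small measure. For (a), note that the transformation induced on $D_n$ is aperiodic, so that $D_n$ has arbitrarily small subsets with saturation $\widehat{D_n}$. For (b), take $t_0\notin d\Z$ with $\mu(f\cap S^{-t_0}f)>0$. By recurrence of $S^d$, a.e.\ $x$ in this set satisfies $S^tx\in f$ for infinitely many $t\in t_0+d\Z$. By local finiteness, we find one such $t$ and a non-null set of points $x$ for which $\{x,S^tx\}$ is discrete. Join two such points $x,x'$ if $\cE$ has an edge between $\{x,S^tx\}$ and $\{x',S^tx'\}$. Coloring this locally finite graph gives arbitrarily small non-null sets $E_1$ for which $E_1\cup S^tE_1$ is discrete.

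The discrete sets form a closed subset of the measure algebra, because a $\liminf$ of discrete sets is discrete. Let $N(E_0)$ be the set of neighbors of points of $E_0$. By local finiteness and Borel--Cantelli, $\mu(N(E_0))\to0$ as $\mu(E_0)\to0$. If $E$ and $E_0$ are discrete, then so is $E_0\cup(E\setminus N(E_0))$. Hence each of our conditions is dense among the discrete sets. By Baire's theorem, there is a discrete set $f'$ with $\mu(f')<\delta$ that controls $S$.

Let $f'_n\subset f'$ be the set of points with first return time $n$. The sets $S^lf'_n$, $0\leq l<n$, partition $p$, and $\gcd\{n\mid\mu(f'_n)>0\}=1$. Alpern's theorem gives sets $e_n$ with $\mu(e_n)=\mu(f'_n)$ such that the $T^le_n$, $0\leq l<n$, partition $p$. Take $y_n\in\cV_e$ from $e_n$ to $f'_n$, and put
$$u=\sum_n\sum_{l=0}^{n-1}S^ly_nT^{-l}\in\cU_e(p).$$
The operators $uTu^*$ and $S$ agree on the projections $S^lf'_nS^{-l}$ with $0\leq l\leq n-2$. So $v=uTu^*S^*+(1-p)$ is supported on $f'$, and $vS=uTu^*$.
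\end{proof}

\section{Examples and remarks}\label{sec.examples}

\subsection{Computing the invariant}

The group $H^3(\cH,\cG,\cK)$ is the cohomology of a mapping cone. With coefficients in $\T$, we thus have the exact sequence
\begin{equation}\label{eq.exact}
H^2(\cH)\oplus H^2(\cK)\to H^2(\cG)\to H^3(\cH,\cG,\cK)\to H^3(\cH)\oplus H^3(\cK)\to H^3(\cG).
\end{equation}
In particular, $H^3(\cH,\cG,\cK)\cong H^3(\cK)$ when $p$ is an isomorphism. Theorem \ref{thmA} specializes as follows.

\begin{enumerate}
\item We have $B'\cap R=\cZ(B)$ iff $p$ is an isomorphism and $n=1$. Then $\cK$ is the orbit equivalence relation of $\cG$. It is hyperfinite, so $\chi$ is trivial. Only $\cG$ and $m$ remain, as in \cite{PSV18}.

\item If $B$ is of type I, for instance abelian, then $\cH$ and $\cG=\cK$ are hyperfinite equivalence relations, and $\chi$ is trivial by \eqref{eq.exact}. These subalgebras are classified by $m$, $n$ and the class-bijective extension $\cG\to\cH$.

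\item The regular subalgebras for which both $B$ and $B'\cap R$ are II$_1$ factors correspond bijectively to the isomorphism classes of triples $(\Gamma,L,\eta)$. Here $\Gamma$ is a countable amenable group, $L$ is a normal subgroup and $\eta\in H^3(\Gamma/L,\T)$.

\item The class $\chi$ contains more than the two anomalies. Let $\cH=\Gamma$ be the fundamental group of the Klein bottle, and let $\Z^2<\Gamma$ be its orientation subgroup. Take $Y=\Gamma/\Z^2$, $\cG=\Gamma\ltimes Y$, $\cK=Y\times Y$, $m=\infty$ and $n=1$. The groupoids $\cH$ and $\cK$ have no cohomology in degrees $2$ and $3$. So \eqref{eq.exact} gives $H^3(\cH,\cG,\cK)\cong H^2(\Z^2,\T)\cong\T$. The span has only countably many automorphisms. We obtain uncountably many nonconjugate regular subfactors with $B'\cap R\cong\C^2$, all with the same span and with trivial anomalies.
\end{enumerate}

\subsection{The scope of the vanishing theorem}

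Theorem \ref{thmB} applies to $F*_{w=h}H$ for every word $w\neq e$ that is not a proper power, every amenable group $H$ and every $h\in H$ of infinite order. It can also be iterated. The boundary words of a compact surface of negative Euler characteristic are independent, so both classes are closed under gluing such a surface along its boundary to elements of infinite order.

We do not prove that every treeable group belongs to $\VC$ or $\VCC$, nor do we treat general nonamenable groupoids. Our method needs the words $w_i$ to lie in a free vertex group, because Step 1 of the proof of Theorem \ref{thm.words} chooses the lifts of the generators independently. For this reason, it does not cover all limit groups.

\end{document}
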